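\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,url}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\ra}[1]{\overrightarrow{#1}}
\newcommand{\la}[1]{\overleftarrow{#1}}

\begin{document}

\title[Bivariate spectra of continued fractions and $b$-ary expansions]{On the bivariate multifractal spectrum of continued fractions and $b$-ary expansions: transversality without ergodicity}
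\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute bivariate multifractal spectra for two different dynamical systems, the Gauss map and the multiplication by an integer. The codimensions of the level sets add up, in the whole region where the resulting dimension is positive. This applies to Minkowski's measure paired with a binomial measure, and to L\'evy constants paired with digit frequencies. The main step is an upper bound of Furstenberg type for intersections of sets which need not be closed, nor be made of generic points of an ergodic measure. Its proof combines an incidence count with the sum-product phenomenon for continuants.
\end{abstract}

\maketitle

\section{Introduction}

The aim of this article is to carry out the simultaneous multifractal analysis of two objects built on unrelated expansions of real numbers, namely continued fractions and expansions in an integer base.

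The local dimension of a Borel probability measure $\mu$ on $[0,1]$ at a point $x$ is
$$\dim(\mu,x)=\lim_{r\to0^+}\frac{\log\mu(B(x,r))}{\log r},$$
when this limit exists. We write $\dim_H$ and $\dim_P$ for the Hausdorff and packing dimensions, and $E_\mu(H)=\{x:\dim(\mu,x)=H\}$. The multifractal spectrum of $\mu$ and the bivariate spectrum of a pair $(\mu,\nu)$ are
$$D_\mu(H)=\dim_HE_\mu(H),\qquad D_{\mu,\nu}(H_1,H_2)=\dim_H\big(E_\mu(H_1)\cap E_\nu(H_2)\big).$$

Such joint spectra are well understood when both quantities are read on the same symbolic coding \cite{BS,BSS,Ol,AB}. At the opposite end, for unrelated measures, one expects the \emph{codimension formula}
\begin{equation}\label{codim}
D_{\mu,\nu}(H_1,H_2)=D_\mu(H_1)+D_\nu(H_2)-1 .
\end{equation}
It goes back to the work of Meneveau, Sreenivasan, Kailasnath and Fan on turbulence \cite{MSKF}, and its scope is discussed in \cite{J1,J2}. No general principle provides even an upper bound. Indeed, Seuret \cite{Se} showed that, for lower local dimensions, the bivariate spectrum and the natural Legendre spectrum may have disjoint supports. He also stressed that very few bivariate spectra are known, because computing one requires measuring intersections of fractal sets.

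For two different expanding maps, these intersections are the subject of Furstenberg's conjectures \cite{Fu}. Shmerkin \cite{Sh} and Wu \cite{Wu} (see also Austin \cite{Au}) proved that
\begin{equation}\label{SW}
\dim_H(A\cap g(B))\le\max(0,\dim_HA+\dim_HB-1)
\end{equation}
when $g$ is an invertible affine map and $A,B$ are closed sets, invariant under multiplication by two multiplicatively independent integers. For the Gauss map and an integer base, Hochman and Shmerkin \cite{HS} obtained normality results, and the simultaneous smallness of the two entropies is considered in \cite{Te}.

An inequality like \eqref{SW}, even if granted for all closed invariant sets and all ergodic measures, does not give the upper bound in \eqref{codim}. A joint level set may contain points whose two expansions switch together between very different regimes, on stretches which are long but negligible compared with their rank. On a stretch where the two dimensions add up to less than $1$, \eqref{SW} only says that no dimension is gained. Formula \eqref{codim} requires that the deficit be paid by the preceding stretches. Arguing stretch by stretch leads only to the concave envelope of $\max(0,D_\mu+D_\nu-1)$, which is too large in general. Our first result is an intersection bound without this defect.

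\medskip

Fix an integer $b\ge2$. A \emph{word} is a finite sequence $w=(a_1,\dots,a_k)$ of positive integers, and $q(w)$ is the denominator of $[0;a_1,\dots,a_k]$. A \emph{string} is a finite sequence of digits in $\{0,\dots,b-1\}$. Lengths are denoted by $|\cdot|$. To nonempty sets $\cW$ of words and $\cV$ of strings we attach the exponents
$$e(\cW)=\limsup_{R\to\infty}\frac{\log\#\{w\in\cW:q(w)^2\le R\}}{\log R},\quad
e(\cV)=\limsup_{R\to\infty}\frac{\log\#\{d\in\cV:b^{|d|}\le R\}}{\log R}.$$
For an irrational $x=[0;a_1,a_2,\dots]$, put $q_k=q(a_1,\dots,a_k)$ and $q_0=1$. We call $x$ \emph{regular} if $\log q_{k+1}/\log q_k\to1$, that is, if its irrationality exponent is $2$. The $b$-ary digits of the fractional part of $y\in\R$ are denoted by $d_1,d_2,\dots$

\begin{definition}
$X(\cW)$ is the set of regular $x$ such that, for every $\lambda>1$, one has $(a_{i+1},\dots,a_j)\in\cW$ whenever $j$ is large enough, $0\le i<j$ and $q_j\ge q_i^\lambda$.

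$Y(\cV)$ is the set of $y\in\R$ such that, for every $\lambda>1$, one has $d_{i+1}\cdots d_j\in\cV$ whenever $j$ is large enough, $0\le i<j$ and $j\ge\lambda i$.
\end{definition}

Only the portions of the expansions whose size is comparable to their rank are constrained. Nothing is assumed at shorter scales.

\begin{theorem}\label{th-upper}
For all $\cW$ and $\cV$, all $\theta\neq0$ and all $\tau\in\R$,
$$\dim_P\{x\in X(\cW):\theta x+\tau\in Y(\cV)\}\le\max\big(0,\,e(\cW)+e(\cV)-1\big).$$
\end{theorem}

Our second result is the computation of the joint level sets. A function $\Phi$ on words or on strings, with values in a Euclidean space, is \emph{quasi-additive} if $\Phi(uv)-\Phi(u)-\Phi(v)$ is bounded. Examples are Birkhoff sums of H\"older potentials, sums of arbitrary functions of the letters, and logarithms of quasi-Bernoulli measures of cylinders. For quasi-additive $\Phi$ on words and $\Psi$ on strings, set
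\begin{align*}
X_\Phi(\alpha)&=\Big\{x\text{ regular}:\lim_{k\to\infty}\frac{\Phi(a_1,\dots,a_k)}{\log q_k^2}=\alpha\Big\},\\
Y_\Psi(\beta)&=\Big\{y\in\R:\lim_{n\to\infty}\frac{\Psi(d_1\cdots d_n)}{\log b^n}=\beta\Big\}.
\end{align*}
We only consider those $\alpha,\beta$ for which these two sets are nonempty.

\begin{theorem}\label{th-main}
Let $\theta\ne0$ and $\tau\in\R$. Put
\begin{align*}
E(\alpha,\beta)&=\{x\in X_\Phi(\alpha):\theta x+\tau\in Y_\Psi(\beta)\},\\
s(\alpha,\beta)&=\dim_HX_\Phi(\alpha)+\dim_HY_\Psi(\beta)-1 .
\end{align*}
\begin{enumerate}
\item If $s(\alpha,\beta)>0$, then $\dim_HE(\alpha,\beta)=\dim_PE(\alpha,\beta)=s(\alpha,\beta)$.
\item The union of all the sets $E(\alpha,\beta)$ with $s(\alpha,\beta)\le0$ is empty or has packing dimension zero.
\end{enumerate}
\end{theorem}

Since $\Phi$ and $\Psi$ are vector valued, any finite number of quantities may be analyzed on each side. We single out two cases.

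Minkowski's measure $\mu_?$, whose distribution function is the question mark function, makes the partial quotients independent with $\mu_?(a_k=j)=2^{-j}$. Its spectrum is computed in \cite{KS}. The binomial measure $\mu_p$ makes the binary digits independent with law $(p,1-p)$. For $p\in(0,1)\setminus\{1/2\}$, let $H_{\min}<H_{\max}$ be the two numbers $-\log_2p$ and $-\log_2(1-p)$.

\begin{theorem}\label{th-measures}
Let $H_1\in(0,\infty)$ and $H_2\in(H_{\min},H_{\max})$. If $D_{\mu_?}(H_1)+D_{\mu_p}(H_2)>1$, then
$$D_{\mu_?,\mu_p}(H_1,H_2)=D_{\mu_?}(H_1)+D_{\mu_p}(H_2)-1 .$$
Otherwise, $E_{\mu_?}(H_1)\cap E_{\mu_p}(H_2)$ is empty or has packing dimension zero.
\end{theorem}

Next, for $\gamma>\log\frac{1+\sqrt5}2$, let $D_{\rm L}(\gamma)$ be the Hausdorff dimension of the set of numbers with L\'evy constant $\lim\frac1k\log q_k=\gamma$, see \cite{PW,FLWW}. Such numbers are regular. Take $\Phi(w)=|w|$, and let $\Psi$ count the occurrences of each digit. Theorem \ref{th-main} and Eggleston's formula \cite{Eg} then give the following.

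\begin{corollary}
The set of numbers with L\'evy constant $\gamma$ and $b$-ary digit frequencies $(p_0,\dots,p_{b-1})$ has Hausdorff and packing dimension
$$D_{\rm L}(\gamma)-\sum_ip_i\log_bp_i-1$$
when this quantity is positive. Otherwise it is empty or has dimension zero.
\end{corollary}

Let us describe the method and its sources. As in \cite{Fu,MY}, we zoom in along a point and follow the relative position of the two expansions. This position is a M\"obius map, whose slope is essentially $b^n/q_k^2$.
\begin{itemize}
\item If the intersection is too large, a double count confines the slope to a small set, determined by the nearby letters and digits. This is a finite version of the way the slices through a point are used by Wu \cite{Wu} and Austin \cite{Au}.
\item Continuants of independent random words are almost uniformly distributed at exponentially small scales, however irregular the law of the words. Here we adapt the use of Bourgain's sum-product theorem \cite{Bo} by Bourgain and Dyatlov \cite{BD}. See \cite{Ka,JS} for earlier Fourier estimates on continued fractions.
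\item The two facts force the number of blocks in use to drop by a fixed power at a larger scale, and this cannot be repeated indefinitely. The scheme is in the spirit of Tao's entropy decrement argument \cite{Ta}.
\end{itemize}
The outcome is one counting estimate, Proposition \ref{prop-count}. It gives the upper bounds, which are the main point of the article, and we also deduce the lower bound from it.

Three questions are not settled here. We do not treat two integer bases, for which the slope takes too few values for our argument. We work with limit local dimensions, so that for the lower local dimensions of \cite{Se} our results only give a lower bound. Finally, we do not decide whether $E(\alpha,\beta)$ is empty when $s(\alpha,\beta)\le0$.

Section \ref{sec-not} gathers notations and standard facts. Section \ref{sec-prelim} deals with random continuants. Theorems \ref{th-upper}, \ref{th-main} and \ref{th-measures} are proved in Sections \ref{sec-upper}, \ref{sec-lower} and \ref{sec-measures} respectively.

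\section{Some notations and standard results}\label{sec-not}

\subsection{Notations}
Balls are closed, and $A\asymp B$ means that $A/B$ is bounded above and below by positive constants. The first $n$ digits of $y\in\R$ are identified with the residue $\lfloor b^ny\rfloor$ modulo $b^n$. For $w=(a_1,\dots,a_k)$ and $t\in[0,1]$, we write
$$\ra w=[0;a_1,\dots,a_k],\qquad \la w=[0;a_k,\dots,a_1],\qquad f_w(t)=[0;a_1,\dots,a_{k-1},a_k+t],$$
and $I_w=f_w([0,1])$. For the empty word, $q=1$, both arrows are $0$, and $f_w$ is the identity.

\subsection{Continuants}
The function $q$ is invariant under reversal of the word, and $|w|=O(1+\log q(w))$. The following identities are classical \cite{Kh}:
\begin{equation}\label{ident}
q(uv)=q(u)q(v)\,(1+\la u\,\ra v),\qquad
f_w(t)=\ra w+\frac{(-1)^{|w|}}{q(w)^2}\cdot\frac t{1+\la w\,t}.
\end{equation}

\begin{lemma}\label{lem-cf}
\begin{enumerate}
\item One has $|\ra{wv}-\ra w|\le q(w)^{-2}$ and $|\la{vw}-\la w|\le q(w)^{-2}$.
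\item An interval of length $\sigma$ contains $\ra w$ for at most $2(1+\sigma Q)$ words with $q(w)^2\le Q$. The same holds for $\la w$.
\item If $W=A_0B_1A_1\cdots B_kA_k$, then, up to an error $O(\sum_iq(A_i)^{-2})$,
$$\log q(uWv)=\log q(uA_0)+\log q(A_kv)-\sum_{i=0}^k\log q(A_i)+\sum_{i=1}^k\log q(A_{i-1}B_iA_i).$$
\item For all words $u,u',v,v',W$, one has $\dfrac{q(uWv)\,q(u'Wv')}{q(uWv')\,q(u'Wv)}=1+\Delta$, where
$$\Delta=(-1)^{|W|}\,(\la u-\la{u'})(\ra v-\ra{v'})\,\frac{q(u)q(u')q(v)q(v')}{q(uWv')\,q(u'Wv)} .$$
In particular $|\Delta|\asymp|\la u-\la{u'}|\,|\ra v-\ra{v'}|\,q(W)^{-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) follows from \eqref{ident} and reversal. For (2), distinct fractions with denominators at most $\sqrt Q$ are at least $1/Q$ apart, and a rational has at most two expansions.

By \eqref{ident} and (1),
$$\log q(uAv)=\log q(uA)+\log q(Av)-\log q(A)+O(q(A)^{-2}).$$
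Using this successively at $A_0,\dots,A_k$ gives (3).

Finally, let $M_W$ be the product of the matrices $\left(\begin{smallmatrix}0&1\\1&a\end{smallmatrix}\right)$ over the letters $a$ of $W$. Then $q(uWv)=q(u)q(v)\,(\la u,1)\,M_W\,(\ra v,1)^{\mathsf T}$. Item (4) follows by taking the determinant of the $2\times2$ matrix formed by the four continuants.
\end{proof}

\subsection{Two tools}
The only deep result that we use is Bourgain's estimate for multiplicative convolutions \cite{Bo}, in the form given in \cite[Proposition 3.2]{BD}.

\begin{theorem}\label{th-bourgain}
For every $\kappa>0$, there are an integer $k\ge1$, $\ep_0\in(0,1)$ and $C>0$ with the following property. Let $|\xi|\ge C$. Let $\mu_1,\dots,\mu_k$ be measures on $[1,2]$, of mass at most $1$, such that $\mu_j(B(x,\sigma))\le\sigma^\kappa$ for all $j$, all $x$ and all $\sigma\in[|\xi|^{-1},|\xi|^{-\ep_0}]$. Then
$$\Big|\int e^{i\xi x_1\cdots x_k}\,d\mu_1(x_1)\cdots d\mu_k(x_k)\Big|\le C|\xi|^{-\ep_0}.$$
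\end{theorem}

We also need an elementary density increment.

\begin{lemma}\label{lem-window}
Let $K\ge2$ and $n>K/\ep$ be integers, where $\ep>0$. If $K^n$ numbers of $[0,1]$ have mean at least $a$, there is an interval of indices $(jK^i,(j+1)K^i]$, with $i\ge1$, whose $K$ equal parts all have mean at least $a-\ep$.
\end{lemma}

\begin{proof}
Start from the whole interval. If an interval of mean $a'\ge a$ is not suitable, one of its parts has mean less than $a'-\ep$. Hence another part has mean at least $a'+\ep/K$, and we pass to it. This cannot happen $n$ times.
\end{proof}

\section{Preliminary results on random continuants}\label{sec-prelim}

In this section all objects depend on a parameter $R$, which tends to infinity along a sequence. The terms $o(1)$ may depend on the fixed integers, and are uniform in all other variables.

Fix $\eta\in(0,1]$. A law on words is \emph{$\eta$-spread} if $q(w)^2=R^{1+o(1)}$ on its support, and each word has probability at most $R^{-\eta+o(1)}$. Let $w_1,w_2,\dots$ be independent words with a common $\eta$-spread law.

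We use twice the following consequence of the Cauchy--Schwarz inequality. If $u,v$ are independent, $u',v'$ are independent copies of them, and $F$ is bounded, then
\begin{equation}\label{box}
|\EE F(u,v)|^4\le\EE\big[F(u,v)\overline{F(u,v')}\,\overline{F(u',v)}F(u',v')\big].
\end{equation}

\begin{lemma}\label{lem-nonconc}
Let $j\ge1$ and $s\ge2$ be integers.
\begin{enumerate}
\item Let $J$ be an interval of length at most $R^{-j+o(1)}$. The probability that $\ra{w_1\cdots w_jv}\in J$ for some word $v$ is at most $R^{-j\eta+o(1)}$. The same holds for $\la{vw_1\cdots w_j}$.
\item For all words $A,A'$ and every interval $J$ of length $\sigma\in[R^{-2s},R^{-4}]$,
$$\PP\big(\log q(Aw_1\cdots w_{2s}A')\in J\big)\le\sigma^{\eta/16}R^{o(1)}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By items (1) and (2) of Lemma \ref{lem-cf}, the event forces $w_1\cdots w_j$ to be one of $R^{o(1)}$ words. Each of these has $O(\log R)$ letters, so it can be cut into $j$ pieces in $R^{o(1)}$ ways. Each cutting has probability at most $R^{-j\eta+o(1)}$.

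(2) Put $u=Aw_1\cdots w_s$ and $v=w_{s+1}\cdots w_{2s}A'$, and let $\pi$ be the probability to be bounded. By \eqref{box}, with probability at least $\pi^4$ the logarithms of $q(uv)$, $q(uv')$, $q(u'v)$ and $q(u'v')$ all belong to $J$. Lemma \ref{lem-cf}(4), with $W$ empty, then gives $|\la u-\la{u'}|\,|\ra v-\ra{v'}|=O(\sigma)$. So one of the two factors is $O(\sigma^{1/2})$.

Take $j=\lfloor\frac12\log_R(1/\sigma)\rfloor$. Then $2\le j\le s$ and $\sigma^{1/2}\le R^{-j}\le\sigma^{1/4}$. Item (1) yields $\pi^4\le\sigma^{\eta/4}R^{o(1)}$.
\end{proof}

\begin{lemma}\label{lem-fourier}
There is an integer $m_0$, depending only on $\eta$, such that for every integer $m\ge m_0$, all words $P,P'$ and all $\xi$ with $R^{m_0}\le|\xi|\le R^m$,
$$\big|\EE\exp\big(i\xi\log q(Pw_1\cdots w_mP')\big)\big|\le R^{-\eta/4+o(1)}.$$
\end{lemma}

\begin{proof}
Let $k$ and $\ep_0$ be given by Theorem \ref{th-bourgain} for $\kappa=\eta/32$. Fix an integer $s\ge3+4/\ep_0$, and put $m_0=s+2s(2k+1)$. Let $n$ be the integer such that $R^{n+s}\le|\xi|<R^{n+s+1}$, so that $2s(2k+1)\le n\le m-s$. Write
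$$u=Pw_1,\qquad W=w_2\cdots w_{n+1}=A_0B_1A_1\cdots B_kA_k,\qquad v=w_{n+2}\cdots w_mP'.$$
Here each of $B_1,A_1,\dots,B_k,A_k$ is made of $2s$ of the $w_i$, and $A_0$ is made of the remaining ones, which number at least $2s$. Apply \eqref{box} with $W$ fixed, then Jensen's inequality. With $\Delta$ as in Lemma \ref{lem-cf}(4), we get
\begin{equation}\label{box2}
\big|\EE\, e^{i\xi\log q(uWv)}\big|^4\le\EE\,e^{i\xi\log(1+\Delta)}.
\end{equation}

By Lemma \ref{lem-nonconc}(1), outside an event of probability at most $R^{-\eta+o(1)}$, both $|\la u-\la{u'}|$ and $|\ra v-\ra{v'}|$ are at least $R^{-1}$. Fix such $u,u',v,v'$, and fix the $A_i$. Since $q(W)^2=R^{n+o(1)}$,
$$R^{s-2-o(1)}\le|\xi\Delta|\le R^{s+1+o(1)},\qquad |\xi|\Delta^2\le R^{s+1-n+o(1)}.$$
Apply Lemma \ref{lem-cf}(3) to $q(uWv')$ and to $q(u'Wv)$. The relative error on $\Delta$ is at most $R^{-2s+o(1)}$. Hence
$$\xi\log(1+\Delta)=\xi_1\prod_{i=1}^k\frac{(-1)^{|B_i|}}{q(A_{i-1}B_iA_i)^2}+O(R^{-1}),$$
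where $\xi_1$ does not depend on $B_1,\dots,B_k$.

Split the law of each $B_i$ according to the parity of $|B_i|$, and to the integer $e_i$ for which $x_i=2^{e_i}q(A_{i-1}B_iA_i)^{-2}$ belongs to $[1,2)$. This gives $R^{o(1)}$ product events. On each of them, the main term above equals $\xi'x_1\cdots x_k$, where $\xi'$ is a constant and $R^{s-3}\le|\xi'|\le R^{s+2}$. By the choice of $s$,
$$[|\xi'|^{-1},|\xi'|^{-\ep_0}]\subset[R^{-2s},R^{-4}].$$
For $\sigma$ in this range and $R$ large, Lemma \ref{lem-nonconc}(2) shows that the restricted, unnormalized law of $x_i$ gives mass at most $\sigma^{\eta/32}$ to any ball of radius $\sigma$. By Theorem \ref{th-bourgain}, each product event contributes $O(R^{-4})$.

Altogether, the right-hand side of \eqref{box2} is at most $R^{-\eta+o(1)}+O(R^{-1})$.
\end{proof}

\begin{proposition}\label{prop-slope}
For every integer $m\ge m_0$, there is an integer $M_0=M_0(\eta,m)$ such that, for all words $P,P'$ and every interval $J$ of length $R^{-m}$,
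$$\PP\big(\log q(Pw_1\cdots w_{M_0}P')\in J\big)\le R^{m_0-m+o(1)}.$$
\end{proposition}

\begin{proof}
Let $k=\lceil4m/\eta\rceil$ and $M_0=(3k+2)m$. Write $w_1\cdots w_{M_0}=A_0B_1A_1\cdots B_kA_k$, where each $A_i$ is made of $2m$ words and each $B_i$ of $m$ words. Let $U$ be the logarithm under consideration, and condition on the $A_i$. By Lemma \ref{lem-cf}(3), up to a constant and an error at most $R^{-2m+o(1)}$, $U$ is the sum of the independent variables $\log q(A_{i-1}B_iA_i)$. So for $R^{m_0}\le|\xi|\le R^m$, Lemma \ref{lem-fourier} gives
$$|\EE e^{i\xi U}|\le R^{-k\eta/4+o(1)}+R^{-m+o(1)}\le R^{-m+o(1)}.$$
We conclude with Esseen's inequality \cite{Pe}, by which $\PP(U\in J)\le CR^{-m}\int_{|\xi|\le R^m}|\EE e^{i\xi U}|\,d\xi$ for an absolute constant $C$.
\end{proof}

\section{A counting estimate and proof of Theorem \ref{th-upper}}\label{sec-upper}

\subsection{Charts, blocks and trees}
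A \emph{chart} is a map $g=\theta f_W+\tau$ on $[0,1]$, where $W$ is a word, $\theta\ne0$ and $\tau\in\R$. By \eqref{ident},
\begin{equation}\label{chart}
g(t)=g(0)+r\,\frac t{1+yt},\qquad r=r(g)=\frac{(-1)^{|W|}\theta}{q(W)^2},\quad y=y(g)=\la W .
\end{equation}
We call $r(g)$ the \emph{slope} of $g$. For a word $w$ and an integer $n\ge0$, the map $g^{w,n}=b^n\,g\circ f_w$ is again a chart, and
\begin{equation}\label{zoom}
r(g^{w,n})=\frac{(-1)^{|Ww|}\,b^n\theta}{q(Ww)^2}=\frac{(-1)^{|w|}\,b^n\,r(g)}{q(w)^2(1+y(g)\ra w)^2},\qquad y(g^{w,n})=\la{Ww}.
\end{equation}

A \emph{block of rank $\ell$} is a pair $z=(w,d)$ made of a word and a string of length $\ell$. We always put $R=b^\ell$. A sequence of blocks $(w_i,d_i)_{i\le k}$ of rank $\ell$ is \emph{compatible} with $g$ if, for some $t\in I_{w_1\cdots w_k}$, the first $k\ell$ digits of $g(t)$ are $d_1\cdots d_k$. In that case its first $i$ blocks are compatible with $g$, and the remaining ones are compatible with $g^{w_1\cdots w_i,i\ell}$.

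\begin{proposition}\label{prop-count}
Let $D\ge0$ and $h>\max(0,D-1)$. There are integers $N\ge2$ and $\ell_0$, and a number $\delta>0$, with the following property. Let $\ell\ge\ell_0$, and let $g$ be a chart with $R^{-\delta}\le|r(g)|\le R^\delta$. Let $\cZ$ be a set of at most $R^D$ blocks of rank $\ell$, whose words satisfy $R^{1-\delta}\le q(w)^2\le R^{1+\delta}$. Then at most $R^{hN}$ elements of $\cZ^N$ are compatible with $g$.
\end{proposition}

The set $\cZ$ is arbitrary. The proof goes through the following notion, in which the asymptotic conventions of Section \ref{sec-prelim} are in force.

\begin{definition}
An \emph{$(h,D)$-tree of depth $K$} consists, for infinitely many $\ell$, of a chart $g$ and a nonempty set of sequences of $K$ blocks of rank $\ell$, compatible with $g$. Its \emph{nodes} are the prefixes of these sequences. We require that:
\begin{itemize}
\item[(T1)] $|r(g)|=R^{o(1)}$, and $q(w)^2=R^{1+o(1)}$ for all the blocks $(w,d)$ in use;
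\item[(T2)] at most $R^{D+o(1)}$ different blocks are in use;
\item[(T3)] every node of depth less than $K$ has at least $R^{h-o(1)}$ children.
\end{itemize}
The chart of the node $(w_i,d_i)_{i\le k}$ is $g^{w_1\cdots w_k,k\ell}$.
\end{definition}

Condition (T1) alone has three consequences.
\begin{itemize}
\item[(F1)] By \eqref{zoom}, the chart of every node has a slope of modulus $R^{o(1)}$.
\item[(F2)] Hence this chart maps $I_w$ to an interval of length $R^{-1+o(1)}$, for each word $w$ in use. So a node has at most $R^{o(1)}$ children with a given word. By Lemma \ref{lem-cf}(2), it has at most $R^{1+o(1)}$ children in all.
\item[(F3)] One can \emph{merge} $n$ consecutive blocks into one block of rank $n\ell$, by concatenating the words and the strings. This preserves compatibility and (T1). For fixed $n$, the operation is at most $R^{o(1)}$-to-one.
\end{itemize}

\subsection{The key decrement}

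\begin{lemma}\label{lem-decrement}
Let $h\in(0,1]$ and $\ep>0$. There is an integer $M\ge2$ such that, for all $K\ge1$ and $D\le1+h-\ep$, the existence of an $(h,D)$-tree of depth $KM$ implies that of an $(h,D-1/M)$-tree of depth $K$.
\end{lemma}

\begin{proof}
Take $\eta=h/2$, and let $m_0$ be given by Lemma \ref{lem-fourier}. Fix an integer $m\ge m_0$ such that $m\ep\ge m_0+2$. Let $M_0$ be given by Proposition \ref{prop-slope}, and put
$$M=(2m+1)(M_0+2m).$$
Consider an $(h,D)$-tree of depth $KM$.

\smallskip
{\bf Step 1: a spread law on the blocks.}
Call a word \emph{heavy} if it appears in at least $R^{D-h/2}$ of the blocks in use. There are at most $R^{h/2+o(1)}$ heavy words. By (F2), each node has at most $R^{h/2+o(1)}$ children with a heavy word. So, after deleting all the sequences that contain a heavy word, we still have an $(h,D)$-tree. From now on we work with this tree, and we call $\cZ$ its set of blocks.

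Give the mass $\frac12\max(\#\cZ,R^D)^{-1}$ to each element of $\cZ$, and spread the remaining mass uniformly over the children of the root. We obtain a probability $\rho$ on $\cZ$ such that
\begin{equation}\label{rho}
\rho(z)\ge R^{-D-o(1)}\quad\text{for every }z\in\cZ.
\end{equation}
Since no word is heavy, and by (T3) and (F2), the law of the word under $\rho$ is $\eta$-spread.

\smallskip
{\bf Step 2: the nearby blocks confine the slope.}
Let $Z^-,Z^+\in\cZ^m$. Consider all the nodes whose last $m$ blocks are $Z^-$ and which can be continued by $Z^+$. Let $\Omega(Z^-,Z^+)$ be the set of the numbers $\log|r|$, where $r$ is the slope of such a node. We claim that
\begin{equation}\label{bush}
\Omega(Z^-,Z^+)\text{ is covered by }R^{m(1-\ep)+1+o(1)}\text{ intervals of length }R^{-m}.
\end{equation}

For $Z=(w_i,d_i)_{i\le m}$, let $t(Z)=\ra{w_1\cdots w_m}$, and let $u(Z)=0.d_1\cdots d_m$ in base $b$. Let $y_0=\la W$, where $W$ is the concatenation of the words of $Z^-$, and put $\phi(t)=t/(1+y_0t)$.

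Take one of the above nodes, with chart $g$ and slope $r$. By Lemma \ref{lem-cf}(1), $|y(g)-y_0|\le R^{-m+o(1)}$. So by \eqref{chart}, every continuation $Z\in\cZ^m$ of this node satisfies
$$u(Z)\equiv g(0)+r\,\phi(t(Z))+O(R^{-m+o(1)})\pmod 1 .$$
Subtracting the same relation for $Z^+$ gives
\begin{equation}\label{incid}
u(Z)-u(Z^+)\equiv r\,\big(\phi(t(Z))-\phi(t(Z^+))\big)+O(R^{-m+o(1)})\pmod1 .
\end{equation}
By Lemma \ref{lem-cf}(2) and (F2), only $R^{o(1)}$ children of the node have a cylinder $I_w$ within distance $R^{-1}$ of $t(Z^+)$. So by (T3), at least $R^{mh-o(1)}$ continuations $Z$ satisfy \eqref{incid} together with $|t(Z)-t(Z^+)|\ge R^{-1}$.

Conversely, fix $Z\in\cZ^m$ with $|t(Z)-t(Z^+)|\ge R^{-1}$. We have $\phi'\ge1/4$ and $|r|=R^{o(1)}$. Hence \eqref{incid} confines $\log|r|$ to $R^{o(1)}$ intervals of length $R^{1-m+o(1)}$, which depend only on $Z^-$, $Z^+$ and $Z$.

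By double counting, an $R^{-m}$-separated subset of $\Omega(Z^-,Z^+)$ has at most
$$(\#\cZ)^m\,R^{1+o(1)}\,R^{-mh}\le R^{m(D-h)+1+o(1)}$$
elements. Since $D-h\le1-\ep$, this proves \eqref{bush}.

\smallskip
{\bf Step 3: few sequences satisfy these constraints.}
Cut a sequence of $M$ blocks into $2m+1$ segments. The $j$-th segment consists of $M_0$ blocks, followed by an $m$-tuple $Z_j^-$, followed by an $m$-tuple $Z_j^+$. Given a chart $g$, let $r_j(g)$ be the slope obtained from $g$ by \eqref{zoom}, after reading all the blocks up to the end of $Z_j^-$. If the sequence continues a node with chart $g$, then by definition
$$\log|r_j(g)|\in\Omega(Z_j^-,Z_j^+)\quad\text{for all }j .$$

By (F1), there is a set $\mathcal G$ of at most $R^{2m+o(1)}$ charts such that, for every node, the pair $(\log|r|,y)$ is within $R^{-m}$ of the corresponding pair of some element of $\mathcal G$. By \eqref{zoom}, such a replacement changes $\log|r_j|$ by $O(R^{-m})$. Therefore every sequence of $M$ consecutive blocks in the tree belongs, for some $g\in\mathcal G$, to all the events
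$$E_j(g)=\big\{\operatorname{dist}\big(\log|r_j(g)|,\ \Omega(Z_j^-,Z_j^+)\big)\le CR^{-m}\big\},\qquad1\le j\le2m+1,$$
where $C$ is an absolute constant.

Fix $g\in\mathcal G$, and draw the $M$ blocks independently with law $\rho$. The event $E_j(g)$ depends only on the first $j$ segments. Condition on the first $j-1$ segments and on $Z_j^-,Z_j^+$. By \eqref{zoom}, $\log|r_j(g)|$ is then a constant minus $2\log q(Pw_1\cdots w_{M_0}P')$. Here $P$ and $P'$ are fixed, and the $w_i$ are independent with an $\eta$-spread law. By Proposition \ref{prop-slope} and \eqref{bush}, the conditional probability of $E_j(g)$ is at most
$$R^{m(1-\ep)+1+o(1)}\,R^{m_0-m+o(1)}\le R^{-1+o(1)}.$$

So the sequences of $M$ consecutive blocks that occur in the tree have total $\rho^{\otimes M}$-measure at most $R^{2m+o(1)}R^{-(2m+1)+o(1)}=R^{-1+o(1)}$. By \eqref{rho}, there are at most $R^{DM-1+o(1)}$ of them. Merging the blocks in groups of $M$ and using (F3), we obtain an $(h,D-1/M)$-tree of depth $K$.
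\end{proof}

\subsection{Proof of Proposition \ref{prop-count}}
Fix $h'$ with $\max(0,D-1)<h'<h$. We first check that, for some $K\ge2$, there is no $(h',D)$-tree of depth $K$. If $h'>1$, this follows from (F2). Otherwise, apply Lemma \ref{lem-decrement} with $\ep=1+h'-D$. A tree of depth $M^j$ gives, after $j$ applications, an $(h',D-j/M)$-tree of depth $1$. This contradicts (T2) and (T3) as soon as $D-j/M<h'$.

Let $N=K^n$, where $n$ is an integer larger than $K/(h-h')$. Suppose that no pair $(\delta,\ell_0)$ is suitable. Then, for infinitely many $\ell$, there is a set of more than $R^{hN}$ compatible sequences of $N$ blocks, which satisfies (T1) and (T2).

We pigeonhole on the numbers of children, from the leaves to the root, at the cost of a factor $O(\log R)^N$. We may thus assume that every node of depth $i-1$ has between $c_i$ and $2c_i$ children. Along a subsequence, $\log c_i/\log R$ converges to some $h_i$, which lies in $[0,1]$ by (F2). The mean of the $h_i$ is at least $h$.

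Lemma \ref{lem-window} provides $K$ consecutive groups of levels, of equal size, on each of which the mean of the $h_i$ is at least $h'$. Take as a root any node at the beginning of the first group, and merge the blocks in each group. By (F1) and (F3), this is an $(h',D)$-tree of depth $K$, a contradiction. \qed

\subsection{Proof of Theorem \ref{th-upper}}
Let $D>e(\cW)+e(\cV)$ and $h>\max(0,D-1)$. Take $N$ and $\delta$ from Proposition \ref{prop-count}. We may decrease $\delta$ at will, and we assume that $(1+\delta)e(\cW)+e(\cV)<D$. Let $\cZ_\ell$ be the set of blocks $(w,d)\in\cW\times\cV$ of rank $\ell$ such that $R^{1-\delta}\le q(w)^2\le R^{1+\delta}$. For large $\ell$, one has $\#\cZ_\ell\le R^D$.

Let $x\in X(\cW)$ be such that $\theta x+\tau\in Y(\cV)$. Cut the continued fraction of $x$ at the indices $k_0=0$ and $k_i=\max\{k:q_k^2\le R^i\}$, for $1\le i\le N$. Cut the first $N\ell$ digits of $\theta x+\tau$ into $N$ strings of length $\ell$. This gives $N$ blocks, which are compatible with the chart $t\mapsto\theta t+\tau$. Since $x$ is regular, $q_{k_i}^2=R^{i+o(1)}$. By \eqref{ident} and the definitions of $X(\cW)$ and $Y(\cV)$, these blocks belong to $\cZ_\ell$ for all large $\ell$.

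Let $F_n$ be the set of points for which this holds for all $\ell\ge n$. By Proposition \ref{prop-count}, for every large $\ell$, $F_n$ is covered by at most $R^{hN}$ cylinders of length at most $R^{-(1-\delta)N}$. So the upper box dimension of $F_n$ is at most $h/(1-\delta)$. The same bound holds for $\dim_P\bigcup_nF_n$. Letting $\delta$, $h$ and $D$ decrease gives the result. \qed

\section{Computation of the dimension of the joint level sets}\label{sec-lower}

\subsection{Choosing the partial quotients so as to control the digits}
Let $\cA$ be a finite set of at least two words, all of the same length and with $q\ge2$. Let $\cA^*$ be the set of their concatenations, and put $s_1=e(\cA^*)$. For $Q\ge1$, let $\cA[Q]$ be the set of $w\in\cA^*$ such that $q(w)^2\ge Q$, and that have no proper prefix in $\cA^*$ with this property.

The set $\cA[Q]$ is prefix-free, and its elements satisfy $q(w)^2\le C_0Q$, where $C_0\ge1$ depends only on $\cA$. By \eqref{ident}, $\#\cA[QQ']\asymp\#\cA[Q]\cdot\#\cA[Q']$. Hence, by Fekete's lemma,
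\begin{equation}\label{ahlfors}
\#\cA[Q]\asymp\#\{w\in\cA^*:q(w)^2\le Q\}\asymp Q^{s_1}.
\end{equation}

Let $\cB$ be a nonempty set of strings of length $n_0\ge4$, all beginning with the two digits $0$, $b-1$. Put $b_0=b^{n_0}$ and $s_2=\log\#\cB/\log b_0$. Read as integers, the elements of $\cB$ lie in $[4,b_0-9]$. A string whose length is a multiple of $n_0$ is \emph{$\ep$-correct} if at most a proportion $\ep$ of its consecutive pieces of length $n_0$ lie outside $\cB$.

Finally, fix $C_1\ge8C_0$, and call a chart \emph{admissible} if $C_1^{-1}\le|r(g)|\le C_1$.

\begin{proposition}\label{prop-epoch}
Assume that $s=s_1+s_2-1>0$, and let $0<\ep<s/2$. There is an integer $\Lambda\ge1$ such that, for every admissible chart $g$, there is a prefix-free set of at least $b^{(s-2\ep)\Lambda}$ words $w\in\cA^*$ with the following properties:
\begin{itemize}
\item the chart $g^{w,\Lambda}$ is admissible;
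\item for every $t\in I_w$, the first $\Lambda$ digits of $g(t)$ form a $2\ep$-correct string.
\end{itemize}
\end{proposition}

\begin{proof}
Let $L$ be a large multiple of $n_0$. The implied constants below do not depend on $L$.

The \emph{shape} of an admissible chart $g$ is the cell of the square grid of mesh $b^{-L}$ that contains $(r(g),y(g))$. Its \emph{offset} is the integer $j\in[0,b^L)$ given by the first $L$ digits of $g(0)$. For each shape $S$, fix an admissible chart $g_S$ of this shape with $g_S(0)=0$, and put $\cA_S=\cA[\,|r(g_S)|b^L]$.

Let $g$ have shape $S$ and offset $j$, and let $w\in\cA_S$. By \eqref{zoom}, the slope of $g^{w,L}$ has modulus in $[1/(8C_0),2]$, so this chart is admissible. By \eqref{chart},
\begin{equation}\label{coarse}
g(t)\equiv g_S(\ra w)+jb^{-L}+O(b^{-L})\pmod 1\qquad\text{for all }t\in I_w .
\end{equation}
Say that $w$ is \emph{good for $(S,j)$} if the first $L$ digits of $g(t)$ are $\ep$-correct for all such $g$ and $t$. The pair $(S,j)$ is \emph{good} if at least $b^{(s-\ep)L}$ words are good for it, and \emph{bad} otherwise.

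\smallskip
{\bf Step 1: bad offsets are exponentially rare.}
Put $\gamma=\ep/(4n_0)$ and $c=\gamma^2/(2\log b)$. We show that, for arbitrarily large $L$ and every shape $S$, at most $b^{(1-c)L}$ offsets $j$ give a bad pair.

Let $n(j)$ be the number of $w\in\cA_S$ for which the first $L$ digits of $g_S(\ra w)+jb^{-L}$ are $0$-correct. For fixed $w$, these digits run over all strings of length $L$ as $j$ varies. So by \eqref{ahlfors}, the mean value of $n(j)$ is $\asymp b^{sL}$.

Now apply Proposition \ref{prop-count} with $h=s+c/2$ and $D=s+1+c/4$. Take for $L$ a large multiple of $Nn_0$, and put $\ell=L/N$. Each $w\in\cA_S$ can be cut into $N$ elements of $\cA^*$ with $q^2\asymp R$. By \eqref{ahlfors}, there are $O(R^{s+1})$ blocks made of such a word and a $0$-correct string. Applying the proposition to the chart $g_S+jb^{-L}$, we obtain
$$n(j)\le b^{(s+c/2)L}\quad\text{for all }j.$$
Comparing with the mean value, the set $G=\{j:n(j)\ge b^{(s-\ep)L}\}$ has density at least $b^{-cL}=e^{-\gamma^2L/2}$, for large $L$.

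View the offsets as strings of length $L$, and let $f$ be the Hamming distance to $G$. For the uniform probability, the bounded differences inequality \cite{McD} says that each of the events $f\le\EE f-u$ and $f\ge\EE f+u$ has probability at most $e^{-2u^2/L}$. The first bound gives $\EE f\le\gamma L/2$. The second one then gives $\PP(f>\gamma L)\le b^{-cL}$.

It remains to check that $(S,j')$ is good when $j'$ is within Hamming distance $\gamma L$ of some $j\in G$. Let $w$ be counted in $n(j)$, and let $d$ be the corresponding $0$-correct string. Let $g$ have shape $S$ and offset $j'$, and let $t\in I_w$. By \eqref{coarse}, the first $L$ digits of $g(t)$ are $d+(j'-j)+O(1)$ modulo $b^L$. Write
$$(j'-j)+O(1)=\sum_ie_ib_0^i,\qquad|e_i|<2b_0,$$
with at most $\gamma L+O(1)$ nonzero coefficients, and add this number to $d$ in base $b_0$. All the carries have modulus at most $2$. Since the $b_0$-ary digits of $d$ lie in $[4,b_0-9]$, no carry leaves a place where $e_i=0$. So at most $2\gamma L+O(1)\le\ep L/n_0$ pieces of $d$ are changed, and $w$ is good for $(S,j')$.

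\smallskip
{\bf Step 2: the construction.}
Let $\Gamma=\lceil b^{(s-\ep)L}\rceil$. For each pair $(S,j)$, select exactly $\Gamma$ words of $\cA_S$, and take good words if the pair is good. This is possible for large $L$ by \eqref{ahlfors}.

A \emph{step} from an admissible chart $g$ consists in choosing one of the $\Gamma$ words $w$ selected for its shape and offset, and in moving to $g^{w,L}$. The step is called bad if the pair attached to $g$ is bad. From any admissible chart there are $\Gamma^n$ paths of $n$ steps, and their concatenated words form a prefix-free set. We shall prove that, for some large $n$ independent of the initial chart, at least half of these paths have at most $\ep n$ bad steps. The proposition then follows with $\Lambda=nL$.

\smallskip
{\bf Step 3: bad steps are rare.}
Consider a path of $n_1$ steps, from any admissible chart $g$, with at least $\ep n_1/2$ bad steps. Let $w$ be its concatenated word, and let $d$ be the first $n_1L$ digits of $g(t)$ for some $t\in I_w$. Denote by $\cZ$ the set of all the blocks $(w,d)$ obtained in this way. They have rank $\ell=n_1L$. They satisfy $q(w)^2\asymp R$, since the initial and final charts are both admissible.

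Let us count these blocks. There are $O(b^{2L})$ initial shapes, and at most $2^{n_1}$ possible sets of bad steps. At each step:
\begin{itemize}
\item the initial shape and the previous words leave $O(1)$ possibilities for the current shape, by \eqref{zoom} and Lemma \ref{lem-cf}(1), applied to the concatenation of all the previous words;
\item there are $b^L$ possible offsets, and at most $b^{(1-c)L}$ if the step is bad;
\item there are $\Gamma$ possible words, and then $O(1)$ possible strings, by \eqref{coarse}.
\end{itemize}
Hence, for a constant $C$ independent of $L$ and $n_1$,
$$\#\cZ\le Cb^{2L}\big(Cb^{(1+s-\ep)L}\big)^{n_1}b^{-c\ep Ln_1/2}.$$
Fix $L$ as in Step 1, and so large that $C\le b^{c\ep L/8}$. For all large $n_1$, we get $\#\cZ\le R^D$ with $D=1+s-\ep-c\ep/4$.

Choose $h$ with $\max(0,D-1)<h<s-\ep$, and let $N$ now be the integer given by Proposition \ref{prop-count} for this pair $(D,h)$. From any admissible chart there are at least $R^{(s-\ep)N}$ paths made of $N$ groups of $n_1$ steps. Distinct paths give distinct compatible sequences of blocks. So at most $R^{hN}$ of these paths have at least $\ep n_1/2$ bad steps in each of the $N$ groups. Their proportion tends to $0$ as $n_1\to\infty$, uniformly in the chart.

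Finally, fix an integer $k>2N/\ep$, and let $n=N^kn_2$. Suppose that a path of $n$ steps has more than $\ep n$ bad steps. Apply Lemma \ref{lem-window} to the proportions of bad steps in its $N^k$ successive groups of $n_2$ steps. We find $N$ consecutive groups of $n_1=N^in_2$ steps, for some $0\le i<k$, each with at least $\ep n_1/2$ bad steps. The number of possible positions and sizes of these groups is bounded independently of $n_2$. So the proportion of paths with more than $\ep n$ bad steps tends to $0$ as $n_2\to\infty$, uniformly in the initial chart.
\end{proof}

\subsection{Proof of Theorem \ref{th-main}}
For $\ep>0$, define
\begin{align*}
\cW_\ep&=\big\{w:|\Phi(w)-\alpha\log q(w)^2|\le\ep\log q(w)^2\big\},\\
\cV_\ep&=\big\{d:|\Psi(d)-\beta\log b^{|d|}|\le\ep\log b^{|d|}\big\},
\end{align*}
and put $e_1=\lim_{\ep\to0}e(\cW_\ep)$ and $e_2=\lim_{\ep\to0}e(\cV_\ep)$. Both numbers lie in $[0,1]$.

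\smallskip
{\bf Upper bound.}
The functions $\Phi$, $\Psi$ and $\log q$ are quasi-additive. Therefore
\begin{equation}\label{incl}
X_\Phi(\alpha')\subset X(\cW_\ep)\quad\text{and}\quad Y_\Psi(\beta')\subset Y(\cV_\ep)\qquad\text{if }|\alpha'-\alpha|<\ep\text{ and }|\beta'-\beta|<\ep .
\end{equation}
Theorem \ref{th-upper} gives $\dim_PE(\alpha,\beta)\le\max(0,e_1+e_2-1)$.

\smallskip
{\bf Lower bound.}
Assume that $e_1+e_2>1$, and let $\ep>0$ be small. By pigeonholing, there are arbitrarily large $Q$ for which $\cW_\ep$ contains a set $\cA$ of at least $Q^{e_1-\ep}$ words of equal length, with $Q/2\le q(w)^2\le Q$. A concatenation of $n$ of them has $q^2\le(4Q)^n$. So $s_1\ge e_1-2\ep$ if $Q$ is large. Moreover, for large $Q$, quasi-additivity gives
\begin{equation}\label{statA}
|\Phi(w)-\alpha\log q(w)^2|\le2\ep\log q(w)^2\quad\text{for all nonempty }w\in\cA^*.
\end{equation}
Similarly, take many strings of $\cV_\ep$ of the same large length, and put the two digits $0$, $b-1$ in front of each. This gives a set $\cB$ with $s_2\ge e_2-2\ep$. Since $\Psi(d)=O(|d|)$, for a large enough length we have
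\begin{equation}\label{statB}
|\Psi(d)-\beta\log b^{|d|}|=O(\ep|d|)\quad\text{for every $2\ep$-correct string }d,
\end{equation}
with a constant depending only on $\Psi$, $\beta$ and $b$.

Perform this for a sequence $\ep_i\to0$, with increasing constants $C_{1,i}\ge\max(|\theta|,|\theta|^{-1})$. Let $\Lambda_i$ be given by Proposition \ref{prop-epoch}. Start from the chart $t\mapsto\theta t+\tau$. Apply the proposition $n_1$ times with the first set of data, then $n_2$ times with the second one, and so on, each time to the charts produced by the previous application.

Only finitely many words and strings can be appended by one application at stage $i+1$. So we can choose $n_i$ so large that $\ep_in_i\Lambda_i$ exceeds $\Lambda_{i+1}$, $\log C_{1,i+1}$, and the values of $\log q$, $|\Phi|$ and $|\Psi|$ on all the prefixes of these words and strings.

Let $F$ be the set of continued fractions thus constructed. After a number of applications which fixes $n$ digits, the word $W$ built so far satisfies $q(W)^2=b^{n+o(n)}$, by admissibility and \eqref{zoom}. The ratio of two successive values of $n$ tends to $1$. Hence the points of $F$ are regular. By \eqref{statA}, \eqref{statB} and the choice of the $n_i$, we have $F\subset E(\alpha,\beta)$.

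Distribute a unit mass on $F$, evenly among the choices available at each application. Each word $W$ as above receives a mass at most $b^{-(e_1+e_2-1-o(1))n}$. By Lemma \ref{lem-cf}(2), an interval of length $b^{-n}$ meets at most $b^{o(n)}$ of the cylinders $I_W$. The mass distribution principle gives
\begin{equation}\label{lower}
\dim_HE(\alpha,\beta)\ge e_1+e_2-1 .
\end{equation}

\smallskip
{\bf Conclusion.}
Covering by the cylinders of $\cW_\ep$ and of $\cV_\ep$ shows that $\dim_HX_\Phi(\alpha)\le e_1$ and $\dim_HY_\Psi(\beta)\le e_2$. When $e_1>0$, the reverse of the first inequality is \eqref{lower} applied with $\Psi=0$ and $\beta=0$, in which case $e_2=1$. When $e_2>0$, the reverse of the second one is \eqref{lower} applied with $\Phi=0$ and $\alpha=0$, in which case $e_1=1$. So $s(\alpha,\beta)=e_1+e_2-1$, and item (1) is proved.

For item (2), fix $\delta>0$. For each pair with $s(\alpha,\beta)\le0$, choose $\ep$ such that $e(\cW_\ep)+e(\cV_\ep)\le1+\delta$. By \eqref{incl} and Theorem \ref{th-upper}, the union of the sets $E(\alpha',\beta')$ over a neighborhood of $(\alpha,\beta)$ has packing dimension at most $\delta$. Countably many of these neighborhoods cover all the pairs under consideration, and $\delta$ is arbitrary. \qed

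\section{The case of the Minkowski and binomial measures}\label{sec-measures}

Take $b=2$, and let $J_d$ be the dyadic interval coded by the string $d$. The functions
$$\Phi(w)=-\log\mu_?(I_w)=(a_1+\dots+a_k)\log2,\qquad\Psi(d)=-\log\mu_p(J_d)$$
are additive. Theorem \ref{th-measures} follows from Theorem \ref{th-main}, with $\theta=1$ and $\tau=0$, and from the next two lemmas. They allow us to pass from balls to cylinders, outside a countable set.

\begin{lemma}
Let $H\in(0,\infty)$, and let $x\in(0,1)$ be irrational. Then $\dim(\mu_?,x)=H$ if and only if $x\in X_\Phi(H)$.
\end{lemma}

\begin{proof}
Let $w=(a_1,\dots,a_k)$. The endpoints of $I_w$ have denominators at most $2q_k$, and $q_{k+5}\ge8q_k$. So they are at distance at least $4q_{k+5}^{-2}$ from the convergent of order $k+5$ of $x$. Hence
$$B(x,q_{k+5}^{-2})\subset I_w\subset B(x,q_k^{-2}).$$
For regular $x$, this shows that the two limits exist simultaneously and agree.

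It remains to see that a finite local dimension forces $x$ to be regular. Suppose that $a=a_{k+1}\ge2$. Since $|f_w'|\ge1/(4q_k^2)$, the ball with center $x$ and radius $1/(4q_k^2(a+1))$ is contained in $f_w([0,2/a])$. This interval has measure at most $2^{1-\lfloor a/2\rfloor}$. So $a=O(\log q_k+\log a)$. Therefore $a_{k+1}=O(\log q_k)$, and $x$ is regular.
\end{proof}

\begin{lemma}
Let $H\in(H_{\min},H_{\max})$, and let $x\in(0,1)$ be irrational. Then $\dim(\mu_p,x)=H$ if and only if $x\in Y_\Psi(H)$.
\end{lemma}

\begin{proof}
Let $\rho_n$ be the length of the run of equal digits of $x$ that starts at rank $n+1$. Then
$$B(x,2^{-n-\rho_n-1})\subset\overline{J_{d_1\cdots d_n}}\subset B(x,2^{-n}).$$
So it is enough to show that each of the two properties implies $\rho_n=o(n)$. Suppose that $\rho_n\ge\ep n$ for some $\ep>0$ and infinitely many $n$.

Along such a run, $-\log_2\mu_p(J_{d_1\cdots d_{n+j}})$ is an affine function of $j$, with slope $H_{\min}$ or $H_{\max}$. So $x\notin Y_\Psi(H)$.

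Moreover, $x$ is within $2^{-n-\rho_n}$ of a dyadic point of generation $n$. Let $A$ and $A'$ be the masses of the dyadic intervals of generation $n$ to the right and to the left of this point. For $1\le j\le\ep n-1$,
$$\mu_p(B(x,2^{-n-j}))\asymp Ap^j+A'(1-p)^j .$$
Hence, on a range of at least $\ep n/3$ consecutive values of $j$, the quantity $-\log_2\mu_p(B(x,2^{-n-j}))$ is within $O(1)$ of an affine function with slope $H_{\min}$ or $H_{\max}$. It cannot equal $H(n+j)+o(n)$ on this range, so $x\notin E_{\mu_p}(H)$.
\end{proof}

\end{document}
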